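# The sharp order for almost everywhere Riesz summability on compact manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1\le p\le2$. On every closed Riemannian $n$-manifold, Riesz means of order $\delta>n(1/p-1/2)$ of an $L^p$ function converge almost everywhere. On tori and spheres, Stein's condition $\delta>(n-1)(1/p-1/2)$ suffices. We prove that $n(1/p-1/2)$ is the sharp order for general smooth metrics when $n\ge4$. For every $n\ge3$ we obtain integrable functions whose Riesz means diverge on a set of positive measure at orders strictly above the critical index $(n-1)/2$.

## 1. Introduction

Let $(M,g)$ be a closed smooth Riemannian manifold of dimension $n$, with Laplacian $\Delta\ge0$. Put
$$S^\delta_\lambda f=(1-\Delta/\lambda^2)_+^\delta f,\qquad S_*^\delta f=\sup_{\lambda>0}|S_\lambda^\delta f|.$$
For $1\le p\le2$, let $\delta_n(p)$ be the infimum of the $\delta\geq 0$ such that $S^\delta_\lambda f\to f$ almost everywhere for every such $(M,g)$ and every $f\in L^p(M)$. The problem is to determine $\delta_n(p)$.

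### Known results

Stein [14] proved almost everywhere convergence on $\mathbb R^n$ and $\mathbb T^n$ for $\delta>(n-1)(1/p-1/2)$. For spheres see Bonami and Clerc [3], and for improvements in the plane see Li and Wu [11].

For general elliptic operators, Hörmander [9] required $\delta>2(n-1)(1/p-1/2)$. Alimov [1] obtained $\delta>n(1/p-1/2)$ for self-adjoint extensions of the Euclidean Laplacian. This condition also suffices on closed manifolds, so
$$\delta_n(p)\le n(1/p-1/2).\tag{1}$$
For $p>1$ this follows from Chen, Lee, Sikora and Yan [4, §3]. The standard argument for $p=1$ is recalled at the end of this section.

For other modes of convergence, the Euclidean index is correct on every closed manifold. Sogge [13] proved $L^1$ norm convergence for $\delta>(n-1)/2$. Christ and Sogge [6] proved convergence in measure at $\delta=(n-1)/2$.

Almost everywhere convergence in $L^1$ fails *at* $\delta=(n-1)/2$ on tori (Stein [15]) and on spheres (Chen, Fan and Zhang [5]). In Euclidean space, Tao [16] showed that $\delta\ge\frac{2n-1}{2p}-\frac n2$ is necessary. None of these lower bounds exceeds Stein's index, and I know of no earlier example on a closed Riemannian manifold that does.

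Larger obstructions are known for partial sums of Sobolev functions for other operators. As reported in [2], Bastys treats an extension of the Laplacian on a noncompact slab, and Ashurov treats pseudodifferential operators.

The preprint [2] also asserts that Stein's condition suffices for elliptic differential operators with discrete spectrum. The proof of its Lemma 2.1 replaces $\sum_j\|g\|_{L^\infty(\Omega_j)}$ by $\|g\|_{L^\infty}$, which is not valid. The following theorem shows that this conclusion fails for Laplace–Beltrami operators.

### New results

Put $\ell_n=0$ for $n\ge4$, and $\ell_3=1/4$.

**Theorem 1.** *Let $M$ be any closed manifold of dimension $n\ge3$, and let $\varepsilon>0$. There is a smooth metric on $M$ with the following property. Whenever $1\le p<2$ and*
$$0\le\delta<n\Big(\frac1p-\frac12\Big)-\ell_n-\varepsilon,\tag{2}$$
*there is $f\in L^p(M)$ such that $\limsup_{\lambda\to\infty}|S_\lambda^\delta f|=\infty$ on a set of positive measure.*

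**Corollary.** *For all $n\ge4$ and $1\le p\le2$,*
$$\delta_n(p)=n\Big(\frac1p-\frac12\Big).$$
*In particular $\delta_n(1)=n/2$. In dimension three, $5/4\le\delta_3(1)\le3/2$.*

We do not determine $\delta_n(p)$ for $n=2,3$.

### The idea

Following Kolmogorov and Stein, the authors of [5] write the kernel acting on point masses as a sum of waves $e^{i\lambda L_j}$, where the $L_j$ are geodesic lengths. At each observation point they then choose $\lambda$ to align the phases. Their lengths are rationally independent, so aligning $K$ waves typically needs a frequency exponential in $K$. The alignment of geodesics in negative curvature by Jakobson and Polterovich [10] likewise gains a power of $\log\lambda$.

We use the same alignment idea, but design the metric so that it is much cheaper. A horseshoe splits the wave from one source into $K$ waves of amplitude about $K^{-1/2}$. They are indexed by words, and their lengths are, to sufficient accuracy, *linear in the digits of the word*. Dirichlet's box principle then aligns all of them using only $K^{1+\varepsilon}$ frequencies. For $n\geq4$ this gains almost $\lambda^{1/2}$.

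On a closed manifold, waves that leave the horseshoe can return. We first remove them with an absorbing potential and construct a long-time WKB solution, in the spirit of [12]. An absorbing potential acts as an imaginary perturbation of the metric. Subharmonicity, used as in Herman's method [8], transfers the lower bound to a small real perturbation. Baire's theorem finishes the proof.

*The case $p=1$ of (1).* Let $\delta>n/2\geq1$. Convolve $(1-\mu^2/\lambda^2)_+^\delta$ in $\mu$ with an even Schwartz function whose Fourier transform has small support and equals $1$ near $0$. By the Hadamard parametrix, the resulting operator has kernel $O(1+\lambda^n(1+\lambda\operatorname{dist})^{-(n+1)/2-\delta})$. It is therefore dominated by the Hardy–Littlewood maximal function. The remainder $r_\lambda(\mu)$ and its $\lambda$-derivative are $O(\lambda^{-\delta}(1+|\mu-\lambda|)^{-k})$ for every $k$ and all $\mu\ge 0$. Sobolev embedding in $\lambda$ gives
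$$\big\|\sup_{\lambda\ge1}|r_\lambda(\sqrt\Delta)f|\big\|_2\lesssim\|(1+\Delta)^{-\delta/2}f\|_2\lesssim\|f\|_1 .$$

## 2. The metric

Let $m=n-2$, and let $b$ be a large multiple of $100$. Put
$$B=b^m,\qquad \vartheta=B^{-5},\qquad \mathcal A=\{1,\dots,b/100\}^m,\qquad\langle\mathbf a\rangle=\sum_{l=1}^m\mathbf a^{(l)}b^{l-1}.$$
The integers $\langle\mathbf a\rangle$, for $\mathbf a\in\mathcal A\cup\{0\}$, are distinct and lie in $[0,(B-1)/50]$.

**The chamber.** On the box $|x|<1/2$, $|y|_\infty<1/2$, $0<z<1$, where $y\in\mathbb R^m$, use the metric
$$dz^2+B^{2z}dx^2+b^{-2z}|dy|^2 .$$
For $\mathbf a\in\mathcal A\cup\{0\}$, the *top port* and *bottom port* with label $\mathbf a$ are
$$\{|Bx-\langle\mathbf a\rangle|<\tfrac13,\ |y|_\infty<\tfrac13,\ z=1\},\qquad\{|x|<\tfrac13,\ |by-\mathbf a|_\infty<\tfrac13,\ z=0\}.$$
For $\mathbf a\in\mathcal A$, glue the top port to the bottom port by
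$$(x,y,z)\mapsto\big(Bx-\langle\mathbf a\rangle,\ (y+\mathbf a)/b,\ z-1\big).$$
This map preserves the formula for the metric, so the glued metric is smooth.

**The sink.** Attach to the top port $0$ the tube
$$|x'|<\tfrac13,\qquad|y'-e_1|_\infty<\tfrac1{3b},\qquad z'\ge0,$$
using $(x',y',z')=(Bx,\ e_1+y/b,\ z-1)$. Give it the metric
$$dz'^2+h(z')^2dx'^2+b^{-2z'}|dy'|^2,$$
where $h\ge1$ is smooth, $h=B^{z'}$ near $0$, and $h=1$ for $z'\ge1/2$.

The tube injects into the quotient of $(-\frac13,\frac13)\times\mathbb R^m\times\mathbb R$ by
$$(x',y',z')\sim(x',\,b^{\sqrt2}y',\,z'+\sqrt2).$$
The metric with $h=1$ descends to this quotient. The *sink* is the union of the tube and the solid torus $|b^{-z'}y'|<b^{-2}$. They meet only where $z'>1$ on the tube, so the metrics agree.

**The source.** The function
$$\phi_0=\vartheta x+\int_0^z(1-\vartheta^2B^{-2t})^{1/2}dt$$
satisfies $|\nabla\phi_0|=1$. Near the bottom port $0$, use as coordinates $r=\phi_0+4$ and the point $\omega$ where the gradient line meets the port. The metric then has the form $dr^2+\gamma_r(\omega)$.

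Identify the port with a small coordinate box in $\mathbb S^{n-1}$. Extend $\gamma_r$ smoothly to smaller $r$, so that it is $r^2$ times the round metric for $r\le3.5$. Then add the Euclidean ball $r<3$.

The resulting manifold is the interior of an orientable handlebody with handles of index $0$ and $1$. Since $n\ge3$, it embeds in a coordinate ball of $M$. Fix a smooth metric $g_0$ on $M$ that agrees with the model metric outside a thin neighbourhood of the boundary of the handlebody. Our approximate solutions will be supported in a fixed compact set that avoids this neighbourhood.

**The perturbations.** Let
$$d(x)=\min_{\mathbf a\in\mathcal A\cup\{0\}}|Bx-\langle\mathbf a\rangle|,$$
and let $\Omega$ be the following part of the chamber:
$$\Omega=\{|x|<0.4,\ |y|_\infty<0.4,\ \tfrac12<z<\tfrac34,\ d(x)>\tfrac1{10}\}.$$
Let $\mathcal V$ be the closure of $C_c^\infty(\Omega;\mathbb R)$ in $C^\infty(M)$. For $v\in\mathcal V$ put $g_v=e^vg_0$. We write $|E|$ for the $g_0$-volume of $E$.

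## 3. Reduction to one frequency scale

For a large integer $T$, put
$$T_0=\lceil\sqrt T\rceil,\qquad A=8\cdot12^m,\qquad Q=(AB)^T,\qquad \nu=\begin{cases}1,&n\ge4,\\ B^T+1,&n=3.\end{cases}$$
We use the frequencies
$$\lambda=\lambda_q=2\pi\vartheta^{-1}B^{T_0}\nu q,\qquad q\in\mathbb Z,\quad Q\le q\le6^{mT}Q,$$
and put $R=\lambda_Q$.

**Conventions.** The letter $C$ denotes constants depending *only on $n$*, and $b$ is taken large in terms of them. Asymptotic notation refers to $T\to\infty$. Its implied constants may depend on $b$, $v$, $\delta$ and orders of differentiation, but not on $q$ or on the height $Z_*$ introduced below. A family of functions is *tame* if its derivatives of order $k$ are $O(C^{(k+1)T})$, with one $C$ for all $k$.

From the definitions,
$$R\ge\max(B^T,A^Tb^{2T}),\qquad R\le\lambda\le6^{mT}R,\qquad B^{T/2}\ge C^{-T}R^{1/2-\ell_n}.\tag{3}$$

**Proposition 2.** *For each large $b$ there is $c_0>0$ with the following property. Let $v\in C_c^\infty(\Omega;\mathbb R)$ and $0<\delta<n/2$. For large $T$ there are $v_T\in\mathcal V$ and $f_T\in C^\infty(M)$ such that $v_T\to v$,*
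$$\|f_T\|_p\le C^TR^{1/2-n(1/p-1/2)}\qquad(1\le p\le2),$$
*and, for the metric $g_{v_T}$,*
$$\big|\{S_*^\delta f_T\ge C^{-T}B^{T/2}R^{-\delta}\}\big|\ge c_0 .$$

*Proof of Theorem 1.* Let $(p,\delta)$ satisfy (2), with $\delta>0$. By (3), the ratio of the threshold in Proposition 2 to $\|f_T\|_p$ is at least $C^{-T}R^\varepsilon$. Choose $b$ with $B^\varepsilon>C$, so that this ratio tends to infinity.

Let $\mathcal O_k$ be the set of $v\in\mathcal V$ for which some smooth $f$ satisfies
$$\|f\|_p<1/k,\qquad|\{S_*^\delta f>1\}|>c_0/2$$
in the metric $g_v$. Proposition 2 shows that $\mathcal O_k$ is dense. It is also open. Indeed, finitely many $\lambda$ witness the second inequality, and each $S_\lambda^\delta f$ depends continuously on $v$ in $L^2$ because $\delta>0$.

By Baire's theorem, some $v$ lies in every $\mathcal O_k$, for all rational pairs $(p,\delta)$ as above. For this metric, $S_*^\delta$ is not continuous in measure at $0\in L^p$. By Banach's principle [7], it would be continuous if $S_*^\delta f$ were finite almost everywhere for every $f\in L^p$. Hence some $f\in L^p$ has $S_*^\delta f=\infty$ on a set of positive measure. The means are bounded for bounded $\lambda$, so the $\limsup$ is infinite there.

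The remaining pairs $(p,\delta)$ follow by slightly increasing $p$ and $\delta$, since means of higher order are averages of means of lower order. ∎

The rest of the paper proves Proposition 2.

## 4. Aligning the phases

Let $\Theta=[-b^{-9},b^{-9}]^m$, and let $\|\cdot\|$ denote distance to $\mathbb Z$. For $\Gamma>0$ and $\theta\in\Theta$, put
$$\kappa_{il}(\theta)=b^{l-1-mi}-\Gamma b^{i-1}\theta_l\qquad(1\le i\le T,\ 1\le l\le m).$$

**Lemma 3.** *For large $T$ and any $\Gamma>0$, the following holds for all $\theta$ in a subset of $\Theta$ of at least half its measure. There is an integer $q\in[Q,6^{mT}Q]$ such that*
$$\|q\kappa_{il}(\theta)\|\le1/b\quad\text{for all }i,l.\tag{4}$$

*Proof.* Divide $(\mathbb R/\mathbb Z)^{mT}$ into $B^T$ boxes of side $1/b$. One box contains more than $(6^mA)^T$ of the points $(q\kappa_{il})_{i,l}$ with $0\le q\le6^{mT}Q$. Subtracting the least such $q$ gives at least $(6^mA)^T$ positive solutions of (4). It suffices to show that the mean over $\theta$ of the number of solutions with $1\le q<Q$ is $o((6^mA)^T)$.

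For such a $q$, let $r\in\{0,\dots,T\}$ be the number of indices $i$ with $b^{-9}\Gamma qb^{i-1}\le1/b$. The conditions (4) with $i\le r$ imply $\|qb^{-k}\|\le2/b$ for $1\le k\le mr$. Each of the lowest $mr$ base-$b$ digits of $q$ then has at most five possible values. For a given $r$, this leaves at most $5^{mr}QB^{-r}$ integers $q$.

Suppose $r\le T-2$. For each $l$, the variable $t=\Gamma qb^{r+1}\theta_l$ is uniformly distributed on an interval of length greater than $2$. The conditions with $i\ge r+2$ leave at most three values for each of the first $T-r-1$ digits of the fractional part of $t$. Hence (4) has probability at most $2^m(3/b)^{m(T-r-1)}$. This bound is trivially true for $r\ge T-1$.

The mean number of solutions is therefore at most
$$\sum_{r=0}^T5^{mr}QB^{-r}\,2^m(3/b)^{m(T-r-1)}\le(T+1)2^mB\,(5^mA)^T.\qquad∎$$

## 5. A damped wave

Fix $v\in C_c^\infty(\Omega;\mathbb R)$, and choose $0<\eta<1/100$ with
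$$\operatorname{supp}v\subset\{d>\tfrac1{10}+3\eta,\ z>\tfrac12+3\eta\}.$$
Choose $0\le V\in C_c^\infty(\Omega)$ that is independent of $y$ for $|y|_\infty\le1/10$. For these $y$, require $V=1$ on
$$|x|\le\tfrac13,\qquad d(x)\ge\tfrac1{10}+\eta,\qquad\tfrac12+\eta\le z\le\tfrac12+2\eta.\tag{5}$$

Define $D$ by $b^D=2^{-T}R$, so that $2T\le D=O(T)$. Put
$$H=\frac{\Delta_{g_v}-\lambda^2}{2\lambda},\qquad\sigma=\frac{T^2}R,\qquad N=\lambda b^{-D}=\frac{2^T\lambda}R,\qquad J=T_0+T.$$
Fix a target height $Z_*\in\{D+kT^{-2}:0\le k\le T^2\}$, and let $t_*=Z_*-1/4$. There are at most $C^TB^T$ pairs $(q,Z_*)$. For each pair we construct an approximate solution of
$$(i\partial_t-H+i\sigma\lambda V)u=0,\qquad0\le t\le t_*.\tag{6}$$

### 5.1 Unfolding

For each word $\alpha=(\mathbf a_1,\dots,\mathbf a_j)\in\mathcal A^j$, $j\ge0$, take a copy $\Sigma_\alpha$ of the $(x,z)$-rectangle of the chamber. Take also a copy $\Sigma_\alpha'$ of the $(x',z')$-strip of the tube. Attach $\Sigma_{\alpha\mathbf a}$ to the top port $\mathbf a$ of $\Sigma_\alpha$, and attach $\Sigma_\alpha'$ to its top port $0$. This gives a tree-like surface $\Sigma$, whose root is $\Sigma_\emptyset$. Put
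$$X_\alpha=\sum_{i=1}^j\langle\mathbf a_i\rangle B^{-i},\qquad Y_\alpha=\sum_{i=1}^j\mathbf a_ib^{i-1}.$$

We use local coordinates $(X,Z)$ on $\Sigma$ and a further variable $Y\in\mathbb R^m$. They are related to the model coordinates by
$$\begin{aligned}
X&=X_\alpha+B^{-j}x,& Z&=j+z,& y&=b^{-j}(Y+Y_\alpha)&&\text{on }\Sigma_\alpha,\\
X&=X_\alpha+B^{-j-1}x',& Z&=j+1+z',& y'&=e_1+b^{-j-1}(Y+Y_\alpha)&&\text{on }\Sigma_\alpha'.
\end{aligned}\tag{7}$$
These formulas are compatible with the gluings. The metric on $\Sigma\times\mathbb R^m$ is
$$dZ^2+\varrho^2dX^2+b^{-2Z}|dY|^2,$$
where $\varrho=B^Z$ on rectangles and $\varrho=B^{j+1}h(z')$ on strips.

On the set $|Y|<b^{Z-5}$, the formulas (7) define a local isometry $\pi$ into the model. To check this, note that $|b^{-j}Y_\alpha|_\infty\le1/99$. A point over a strip maps into the tube if $z'\le3$, and into the solid torus if $z'\ge3$. We lift $V$ to $\Sigma$, where it vanishes on the strips.

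### 5.2 Phases and rays

For $\xi\in\mathbb R^m$ with $|\xi|\le b^{-8}$, and for $Z\le D+2$, put
$$\zeta=\big(1-\vartheta^2\varrho^{-2}-|\xi|^2b^{2(Z-D)}\big)^{1/2},\qquad\Phi=\int_0^Z\zeta\,dZ,\qquad\tau=\int_0^Z\zeta^{-1}dZ.$$
The integrals follow the route from the root. We have $0\le\tau-Z\le1/100$ on the routes used below. On the strips with $|\alpha|=J$, the functions $\Phi$ and $\tau$ do not depend on $\alpha$. We denote them there by $\Phi_J(Z,\xi)$ and $\tau_J(Z,\xi)$.

The phase
$$\phi=\vartheta X+b^{-D}\xi\cdot Y+\Phi$$
satisfies $|\nabla\phi|=1$ exactly. Its gradient lines project to *rays* on $\Sigma$, given by $\dot Z=\zeta$ and $\dot X=\vartheta\varrho^{-2}$.

Let $\mathbf a_*=(1,\dots,1)$ and $x_*=\langle\mathbf a_*\rangle/(B-1)$. Put
$$\widehat X=X+\int_Z^\infty\frac{\vartheta B^{-2t}\,dt}{(1-\vartheta^2B^{-2t})^{1/2}},\qquad t_0(\xi)=\tau_J(Z_*,\xi)-t_*.$$
Choose three bump functions:

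- $\beta=1$ on $|\xi|\le b^{-8}/2$, with support in $|\xi|<b^{-8}$;
- $\psi_1=1$ on $[-\frac1{20},\frac1{20}]$, with support in $[-\frac1{15},\frac1{15}]$;
- $\psi_2=1$ on $[-2,2]$, with support in $[-3,3]$.

On the root rectangle, define
$$c^{\rm in}=\beta(\xi)\,\psi_1\big(B^{T_0}(\widehat X-x_*)\big)\,\psi_2\big(T^2(\tau-t_0(\xi))\big).$$
It is supported in $0.2\le Z\le0.3$. The rays starting in its support have the following properties.

**(a)** *They pass through the port $\mathbf a_*$ in each of the first $T_0$ rectangles, and satisfy $d<1/10$ there. If the next port also has its label in $\mathcal A$, the initial factor $\psi_1$ equals $1$.*

Indeed, $\widehat X$ changes by $O(Tb^{-2D})$ along these rays while they are in rectangles. In the rectangle with word $\mathbf a_*^j$ we have $x=x_*+B^j(\widehat X-x_*)+O(\vartheta)$. Both statements follow from $0<x_*\le1/50$ and the positions of the ports.

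**(b)** *After the first $T_0$ rectangles, $Bx$ (or $x'$) changes by $o(1)$ along a ray within each piece. At time $t_*$, every ray satisfies $|Z-Z_*|\le4T^{-2}$.*

The change is $O(TB^{-T_0})$. At a given height, the values of $\tau$ on the routes that are reached differ by $O(TB^{-2T_0})$. Since $\dot\tau=1$, the second statement follows from the choice of $t_0$.

**(c)** Let $\mathcal K\subset\Sigma$ consist of the set $|x'|\le1/5$ in each strip, and of
$$\{|x|\le\tfrac15,\ z\le\tfrac12+2\eta\}\cup\{d\le\tfrac1{10}+2\eta\}$$
in each rectangle. *If a ray reaches a point outside $\mathcal K$ with $|x|\le0.3$ (or $|x'|\le0.3$), then the integral $W$ of $V$ along it is at least $\eta$.*

If $|x|>1/5$ or $|x'|>1/5$, then by (a) and (b) the ray has crossed the region (5) in the preceding rectangle. Otherwise it has crossed that region in the current rectangle.

### 5.3 Amplitudes

For any phase with $|\nabla\phi|=1$,
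$$(i\partial_t-H+i\sigma\lambda V)(e^{i\lambda\phi}a)=e^{i\lambda\phi}\Big(i\mathcal La-\frac{\Delta a}{2\lambda}\Big),\tag{8}$$
where
$$\mathcal L=\partial_t+\nabla\phi\cdot\nabla+\tfrac12\operatorname{div}\nabla\phi+\sigma\lambda V.$$

On $\Sigma\times\mathbb R^m$ we use amplitudes independent of $Y$, written as
$$a_k=(\varrho\, b^{-mZ}\zeta)^{-1/2}c_k.$$
By integrating along rays, solve
$$\mathcal La_0=0,\quad c_0|_{t=0}=c^{\rm in};\qquad\mathcal La_k=\frac1{2i}\Delta a_{k-1},\quad c_k|_{t=0}=0\quad(k\geq1).$$
Set the amplitudes equal to zero off the rays starting in $\operatorname{supp}c^{\rm in}$. The prefactor in $a_k$ removes the divergence term, so $c_0$ equals $e^{-\sigma\lambda W}$ times the initial value on the ray. In a piece that is reached, the backward ray through any point with $|x|\le0.3$ (or $|x'|\le0.3$) stays in $\Sigma$ down to the root. So the amplitudes are smooth there.

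The backward flow does not expand the piece coordinates $x,x'$. More precisely, suppose $X=B^{-j}x+\text{const}$ in the current piece. At an earlier point of the ray, of height $Z'$, the piece coordinate is
$$B^{j'-j}x-B^{j'}\int_{Z'}^Z\vartheta\varrho^{-2}\zeta^{-1}dZ+\text{const}.$$
Here $j'\le j$, we have $\varrho\ge B^{j'}$ on the range of integration, and $\tau(Z)-\tau(Z')$ is the elapsed time. Thus all derivatives of the backward flow, in piece coordinates and in $\xi$, are bounded by powers of $T$.

Since $\sigma\lambda=T^2\lambda/R$ and $B^{T_0}=e^{o(T)}$, induction on $k$ gives, for derivatives of order $j$,
$$|\partial^jc_k|\le e^{o(T)}(\lambda/R)^{2k+j}e^{-\sigma\lambda W}.\tag{9}$$

Choose a smooth cutoff $\chi$ on $\Sigma$, given by one formula on all rectangles and by one function of $x'$ on all strips. We require that $\chi=1$ near $\mathcal K$, and that $\chi=0$ near the lift of the $(x,z)$-projection of $\operatorname{supp}v$. We also require its support to lie in $\{|x|\le\frac14,\ z\le\frac34\}\cup\{d\le\frac14\}$ on rectangles, and in $|x'|\le\frac14$ on strips. Let $\chi_1\in C_c^\infty(\{|Y|<1\})$ equal $1$ for $|Y|\le1/2$. For a large fixed $k_0$, put
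$$\widetilde u=\chi\,\chi_1(b^{5-Z}Y)\,N^{m/2}\int e^{i\lambda\phi}\sum_{k<k_0}\lambda^{-k}a_k\,d\xi,\qquad u(t,P)=\sum_{\pi(\widetilde P)=P}\widetilde u(t,\widetilde P).$$

**Lemma 4.** *Let $w=u(0)$. Then $w=e^{i\lambda\phi_0}a$, where $a$ is tame and supported in $|x|\le0.1$, $|y|\le b^{-4}$, $0.2\le z\le0.3$. Moreover,*
$$\big\|u(t_*)-e^{-it_*(H-i\sigma\lambda V)}w\big\|_2\le R^{-1}.$$

*Proof.* On the root, $\lambda(\phi-\phi_0)=N\xi\cdot Y+O(N^2/\lambda)$, with the same bound for derivatives of the error. Since $N\le C^T$, the first assertion follows.

Near $\operatorname{supp}\widetilde u$, the map $\pi$ is a local isometry into $(M,g_v)$. Each point has $R^{O(1)}$ preimages there. It therefore suffices to estimate the error in (6) pointwise on the cover. There are three contributions.

1. The truncation of the series leaves the amplitude $-\frac12\lambda^{-k_0}\Delta a_{k_0-1}$. By (9), this contributes $O(R^{O(1)-k_0/2})$.
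2. On $\operatorname{supp}\nabla\chi$, property (c) gives $e^{-\sigma\lambda W}\le e^{-\eta T^2}=O(R^{-\infty})$.
3. Where $\chi_1$ is differentiated, $|Y|\ge b^{Z-5}/2$, whereas $b^D|\nabla_\xi\Phi|\le b^{Z-6}$. Thus $\lambda\phi$ is $N|Y|$ times a function whose $\xi$-gradient has size at least $1/2$ and whose $\xi$-derivatives are bounded. By (9), each integration by parts gains $(\lambda/R)/N=2^{-T}$, up to factors $e^{o(T)}$. This contribution is $O(R^{-\infty})$.

Take $k_0$ large. Since $V\ge0$, the damped evolution is a contraction on $L^2$, and Duhamel's formula finishes the proof. ∎

## 6. The damped wave is large

**Lemma 5.** *There is $c_1=c_1(n,b)>0$ such that, for large $T$, some set $E$ with $|E|\ge c_1$ has the following property. For each $P\in E$, some pair $(q,Z_*)$ gives*
$$|u(t_*,P)|\ge C^{-T}B^{T/2}.$$

*Proof.* For $|x'|\le1/20$, $\theta\in\Theta$ and $D\le Z\le D+1$, put $Y^0=-b^D\nabla_\xi\Phi_J(Z,\theta)$. Let $P$ be the point of the sink with coordinates
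$$\big(x',\ e_1+b^{-J-1}Y^0,\ Z-J-1\big).$$
For these $Z$, the Hessian $\nabla^2_\xi\Phi_J$ is uniformly negative definite, and all $\xi$-derivatives of $\Phi_J$ are bounded. In the coordinates $(x',\,b^{-z'}y',\,z'\bmod\sqrt2)$, volume on the solid torus is Lebesgue measure. Hence $(x',\theta,Z)\mapsto P$ is injective, with Jacobian bounded below in terms of $n$ and $b$.

Choose $Z_*$ within $T^{-2}$ of $Z$. A preimage of $P$ over $\Sigma'_\alpha$ has height $Z+(|\alpha|-J)+k\sqrt2$ for some integer $k$. By (b), it can contribute at time $t_*$ only if
$$\big||\alpha|-J+k\sqrt2\big|\le5T^{-2},\qquad k=O(T).$$
Since $\|k\sqrt2\|\gtrsim1/|k|$ for $k\ne0$, this forces $k=0$ and $|\alpha|=J$. By (a), the first $T_0$ letters of $\alpha$ equal $\mathbf a_*$. The other $T$ letters are arbitrary. The contributing preimages therefore have
$$X=X_\alpha+B^{-J-1}x',\qquad Y=Y^0-Y_\alpha,$$
and both cutoffs equal $1$ there.

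At such a preimage, the phase has a unique critical point $\xi_\alpha=\theta+O(b^{J-D})$. Its critical value is
$$\vartheta X_\alpha-b^{-D}\theta\cdot Y_\alpha+O(b^{2(J-D)})+(\text{a term independent of }\alpha).$$

At $\xi_\alpha$ the factors $\beta$, $\psi_1$ and $\psi_2$ all equal $1$. Also $W=0$. Indeed, the ray has $d\le1/20+o(1)$ in the last rectangle. Every port lies in $|x|\le1/50+1/B$, so the ray has $d<1/10$ in all earlier rectangles. Thus $c_0=1$ at $\xi_\alpha$.

By stationary phase and (9), the contribution of $\alpha$ is
$$K\,e^{i\lambda(\vartheta X_\alpha-b^{-D}\theta\cdot Y_\alpha)}\Big(1+O\big(\lambda b^{2(J-D)}+b^{J-D}+C^T/\lambda\big)\Big).\tag{10}$$
Here $K$ is independent of $\alpha$, and
$$|K|\asymp N^{m/2}\lambda^{-m/2}(B^{J+1}b^{-mZ})^{-1/2}\asymp B^{-J/2}.$$
By (3) and the choice of $A$, the relative error in (10) is at most
$$e^{o(T)}(4\cdot6^m/A)^T=e^{o(T)}2^{-(m+1)T}.$$
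There are $(b/100)^{mT}$ words, so the errors sum to $o(|K|(b/200)^{mT})$.

Put $\Gamma=\vartheta^{-1}B^{T_0}\nu\, b^{T_0-D}$. Since $\nu\equiv1\pmod{B^T}$, the sum of the main terms factors, and its modulus is
$$|K|\prod_{i=1}^T\prod_{l=1}^m\Big|\sum_{a=1}^{b/100}\exp\big(2\pi\sqrt{-1}\,aq\kappa_{il}(\theta)\big)\Big|.$$
For $\theta$ in the set given by Lemma 3, choose $q$ satisfying (4). Every summand then has argument at most $2\pi/100$ in absolute value. So every factor is at least $b/200$, and
$$|u(t_*,P)|\gtrsim B^{-J/2}(b/200)^{mT}\ge C^{-T}B^{T/2}.\qquad∎$$

## 7. Replacing the damping by a change of metric

We use the following remark several times.

**(∗)** Suppose that for each pair $(q,Z_*)$ we have an error of $L^2$ norm at most $C^T/R$. There are at most $C^TB^T$ pairs and $R\ge B^T$. By Chebyshev's inequality, all these errors are at most $1$ outside a set of measure $o(1)$.

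For $s\in\mathbb C$ and each pair, put
$$U_s=e^{-it_*(H+s\lambda V)}w.$$
The Dyson series converges in every Sobolev space, so $U_s$ is an entire function of $s$ with values in $C^\infty(M)$. For $\operatorname{Im}s\le0$ we have $\|U_s\|_2\le\|w\|_2\le C^T$.

For $P\in E$, choose a pair measurably as in Lemma 5. Let $G_s(P)$ be the value at $P$ of the corresponding $U_s$. By Lemma 4 and (∗), after removing a set of measure $o(1)$ from $E$ we have
$$|G_{-i\sigma}|\ge C^{-T}B^{T/2}\quad\text{on }E.$$
Summing the $L^2$ bounds over all pairs gives a constant $C_1=C_1(n)$ such that $\widetilde G_s=C_1^{-T}B^{-T/2}G_s$ satisfies
$$\frac1{|E|}\int_E|\widetilde G_s|^2\le1\qquad(\operatorname{Im}s\le0).\tag{11}$$

The function
$$\Psi(s)=\frac1{|E|}\int_E\log|\widetilde G_s|$$
is subharmonic on $\mathbb C$. By (11) and Jensen's inequality, $\Psi\le0$ on the closed lower half-plane. Also $\Psi(-i\sigma)\ge-CT$.

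The interval $[-\sigma,\sigma]$ has harmonic measure $1/2$ in the lower half-plane, seen from $-i\sigma$. By the two-constants theorem, some **real** $s$ with $|s|\le\sigma$ has $\Psi(s)\ge-2CT$. By (11), the mean of $\log^+|\widetilde G_s|$ is at most $1$. So the mean of $\log^-|\widetilde G_s|$ is at most $2CT+1$. Markov's inequality now gives, with a new $C$,
$$|G_s|\ge C^{-T}B^{T/2}\quad\text{on at least half of }E.\tag{12}$$

Fix this $s$, and put $v_T=v-\log(1+2sV)$. Then $v_T\in\mathcal V$ and $v_T\to v$. Let $\Delta'$ be the Laplacian of $g_{v_T}$, and let $H'=(\Delta'-\lambda^2)/(2\lambda)$. The formula for a conformal change gives
$$H'=H+s\lambda V+2sVH+\lambda^{-1}\mathcal X,$$
where $\mathcal X$ is a vector field of size $O(|s|)$.

The unitary evolution $U(t)=e^{-it(H+s\lambda V)}w$ preserves $\|(H+s\lambda V)U(t)\|_2$. By (8) and the tameness in Lemma 4, it follows that $\|HU(t)\|_2\le C^T$. Hence also $\|\nabla U(t)\|_2\le C^T\lambda$. Duhamel's formula yields
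$$\|e^{-it_*H'}w-U_s\|_2\le C^T/R.$$
Combining this with (12) and (∗), we obtain
$$\max_{(q,Z_*)}|e^{-it_*H'}w|\ge C^{-T}B^{T/2}\quad\text{on a set of measure at least }c_1/3.\tag{13}$$

## 8. From waves to Riesz means

**Lemma 6.** *There are at most $C^T$ smooth functions $f_k$, independent of $(q,Z_*)$, with*
$$\|f_k\|_p\le C^TR^{1/2-n(1/p-1/2)}\qquad(1\le p\le2),$$
*and with the following property. For each pair $(q,Z_*)$ there are tame functions $F_k$, supported in $[-C^T,C^T]$, such that*
$$\Big\|e^{-it_*H'}w-\sum_kF_k(H')f_k\Big\|_2\le C^T/R.$$

*Proof.* Transport $w$ backward for time $3$ along the gradient lines of $r=\phi_0+4$. These lines enter the source without meeting $\Omega$. By (8) with $V=0$, and Duhamel's formula,
$$w=e^{-3iH'}(e^{i\lambda r}a^0)+O_{L^2}(C^T/R).$$
Here $a^0$ is tame and supported in the Euclidean annulus $1<r<3/2$.

Expand $a^0$ in a fixed orthonormal basis of spherical harmonics $\mathcal Y_k$. By tameness, truncation at degree $C^T$ causes an error $O(R^{-\infty})$. This leaves at most $C^T$ terms
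$$w_k=e^{i\lambda r}r^{-(n-1)/2}\varphi_k(r)\mathcal Y_k(\omega),$$
with $\varphi_k$ and $\mathcal Y_k$ tame. Stationary phase on the sphere gives, for $|\mu-\lambda|\le C^T$,
$$\widehat{w_k}(\mu\omega)=\mu^{-(n-1)/2}\big(c_n\widehat{\varphi_k}(\mu-\lambda)\mathcal Y_k(\omega)+O(C^T/R)\big),$$
where $c_n\ne0$ depends only on $n$. For a suitable $C$, both $\widehat{w_k}$ and $\widehat{\varphi_k}(\mu-\lambda)$ are $O(R^{-\infty})$ in $L^2$ outside this range. For $w_k$ this follows from $\|H^jw_k\|_2\lesssim C^{(j+1)T}$, which is a consequence of (8).

Let $\beta_1$ equal $1$ on $[R/2,\,2\cdot6^{mT}R]$, have support in $[R/4,\,4\cdot6^{mT}R]$, and satisfy $|\beta_1^{(j)}(\mu)|\lesssim\mu^{-j}$. Define
$$\widehat{f_k^0}(\mu\omega)=c_n\mu^{-(n-1)/2}\beta_1(\mu)\mathcal Y_k(\omega),\qquad M_k(\mu)=2\int\varphi_k(r)e^{i\lambda r}\cos(\mu r)\,dr.$$
Since $M_k(\mu)=\widehat{\varphi_k}(\mu-\lambda)+\widehat{\varphi_k}(-\mu-\lambda)$, Plancherel's theorem gives
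$$w_k=M_k(\sqrt{\Delta_{\mathbb R^n}})f_k^0+O_{L^2}(C^T/R).$$

Each derivative of $\widehat{f_k^0}$ costs a factor at most $C^T/R$. We may therefore cut $f_k^0$ off smoothly to a ball of radius $C^T/R$, with $L^2$ error $O(R^{-\infty})$. Call the result $f_k$. We have $\|f_k\|_2\le C^TR^{1/2}$, and Hölder's inequality gives the stated $L^p$ bound.

By finite propagation speed, $M_k(\sqrt{\Delta_{\mathbb R^n}})f_k=M_k(\sqrt{\Delta'})f_k$. Finally, take for $F_k(\rho)$ the function
$$e^{-i(t_*+3)\rho}M_k\big(\sqrt{\lambda^2+2\lambda\rho}\big),$$
cut off smoothly to $|\rho|\le C^T$. The cutoff causes an error $O(R^{-\infty})$. ∎

**Lemma 7.** *If $0<\delta<n/2$ and $F\in C_c^\infty(-\lambda,\lambda)$, then pointwise*
$$|F(H')f|\lesssim\lambda^\delta\|F\|_{W^{n+1,1}}\,S_*^\delta f,$$
*where the means are those of $\Delta'$.*

*Proof.* The beta integral and Taylor's formula give
$$F(\rho)=\int F_\delta(t)(t-\rho)_+^\delta\,dt,\qquad F_\delta(t)=c_{n,\delta}\int_0^\infty r^{n-\delta-1}F^{(n+1)}(t+r)\,dr.$$
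Split the last integral smoothly at $r=1$, and integrate by parts $n+1$ times in the outer part. This shows that $\|F_\delta\|_1\lesssim\|F\|_{W^{n+1,1}}$. Also $F_\delta(t)=0$ for $t\ge\lambda$.

The operator $(t-H')_+^\delta$ vanishes for $t\le-\lambda/2$. For $-\lambda/2<t<\lambda$ it equals $(\mu^2/2\lambda)^\delta S_\mu^\delta$, where $\mu^2=\lambda^2+2\lambda t\le3\lambda^2$. The estimate follows. ∎

*End of the proof of Proposition 2.* By (13), Lemmas 6 and 7, and (∗),
$$\max_kS_*^\delta f_k\ge C^{-T}B^{T/2}R^{-\delta}$$
on a set of measure at least $c_1/4$.

Let $f_T=\sum_k\pm f_k$, with independent random signs. For every $f$ we have
$$2S_*^\delta f_k\le S_*^\delta(f+f_k)+S_*^\delta(f-f_k).$$
So at each point, $S_*^\delta f_T\ge\max_kS_*^\delta f_k$ with probability at least $1/2$. Some choice of signs therefore gives the lower bound on a set of measure at least $c_0=c_1/8$. The bound for $\|f_T\|_p$ follows from Lemma 6 and the triangle inequality. This proves Proposition 2, and with it Theorem 1. ∎
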